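\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{expl}{Example}

\def\Ind{\setbox0=\hbox{$x$}\kern\wd0\hbox to 0pt{\hss$\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$\smile$\hss}\kern\wd0}
\def\ind{\mathop{\Ind}\nolimits}
\def\dcl{\mathrm{dcl}}
\def\acl{\mathrm{acl}}
\def\bdd{\mathrm{bdd}}
\def\cb{\mathrm{Cb}}
\def\tp{\mathrm{tp}}
\def\St{\mathrm{St}}
\def\SU{\mathrm{SU}}
\def\Q{\mathcal Q}
\newcommand{\tr}[1]{\langle #1\rangle}

\title[Unidimensional simple theories]{On Galois groups and the supersimplicity of unidimensional simple theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hrushovski used definable Galois groups to prove that unidimensional stable theories are superstable. Shami obtained the analogue for simple theories under two further hypotheses: the language is countable, and hyperimaginaries are eliminated. We remove both, and prove that {\em every} unidimensional simple theory is supersimple, with all types of finite $\SU$-rank. The Galois groups we use are only almost hyperdefinable. The new ingredient is a way of finding generic types in a definable neighbourhood of such a group.
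\end{abstract}

\maketitle

\section{Introduction}

A simple theory is called {\em unidimensional} if no two nonalgebraic types are orthogonal. Answering a question of Shelah, Hrushovski \cite{Hr} proved that a stable unidimensional theory is superstable. His proof is Galois-theoretic. If the structure is not algebraic over the realizations of a minimal type, then an infinite type-definable Galois group appears. This group embeds in a definable one. Nonorthogonality of the generic type of the larger group to the minimal type produces an infinite {\em definable} set of finite rank, and that set controls the whole theory.

The corresponding problem for simple theories is whether unidimensionality implies supersimplicity. A positive answer was given by Shami \cite{Sh04} for small theories, and by Pillay \cite{Pi03} for countable theories with elimination of hyperimaginaries and the weak non finite cover property. Shami \cite{Sh11} then settled the case of all countable theories which eliminate hyperimaginaries. For uncountable languages, and still assuming elimination of hyperimaginaries, he obtained the result for theories which are not essentially $1$-based in a certain topological sense \cite{Sh14}. The proofs in \cite{Pi03,Sh11} use the Baire category theorem in place of groups. As far as we know, the problem has remained open as soon as either hypothesis of \cite{Sh11} is dropped.

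There are two obstacles to using groups. First, the Galois groups given by the work of Ben-Yaacov, Toma\v si\'c and Wagner \cite{BY,BTW,BW} are only {\em almost hyperdefinable}. This is the difficulty raised by Palac\'\i n and Pillay at the end of \cite{PP}, in connection with extending their Galois theory of the strong canonical base property to simple theories. (Under higher amalgamation one gets hyperdefinable groups \cite{DKM}.) Second, the theorem that a type-definable group embeds in a definable group relies on stability.

Here we get around both obstacles and solve the problem in general: every unidimensional simple theory is supersimple (Theorem \ref{ThmMain}). By compactness, the Galois group lies in a definable set on which the group laws hold approximately. In Section 2 we study such ``rough groups''. We enlarge a type by multiplying it by elements very near its stabilizer, and show that this process stops before it leaves the region where multiplication makes sense (Theorem \ref{ThmLocal}). The reason is that otherwise one could pass from a type to a forking extension in arbitrarily small steps, whereas in a unidimensional theory some part of the forking must happen in a single step. In Section 3 this result takes the place of Hrushovski's definable supergroup.

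Our reference for simplicity theory is \cite{Wa}. Throughout, $T$ is a complete simple theory in a language of any size, and $\mathfrak M$ is a monster model. Tuples may be infinite, and models are small elementary substructures of $\mathfrak M$. The closures $\dcl$ and $\bdd$ are taken among hyperimaginaries, and we identify a boundedly closed set with a hyperimaginary enumerating it. Recall that $\bdd(M)=\dcl(M)$ for a model $M$, and that $\bdd(A)$ is the intersection of the sets $\dcl(M)$ containing $A$. We write $\cb(a/A)$ for the canonical base of the Lascar strong type. The independence theorem holds over boundedly closed sets. If $p$ is a complete type over $M$, then ``$x\models p$ and $x\ind_M y$'' is a type-definable condition on $(x,y)$.

A {\em triangle} over $A$ is a triple of hyperimaginaries, pairwise independent over $A$, each bounded over $A$ and the other two. A {\em tetrahedron} over $A$ consists of $A$-independent $u_0,u_1,u_2$ together with $f_{01},f_{12},f_{02}$, such that $(f_{01},f_{12},f_{02})$ and all the $(u_i,u_j,f_{ij})$ are triangles over $A$. This is a special case of a group configuration, so the main theorem of \cite{BY,BTW} (see also \cite{BTW2}) gives:

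\begin{fact}\label{FactGroup}
Given a tetrahedron over $A$, there are a model $M$ with $A\subseteq\dcl(M)$, independent from the tetrahedron over $A$, and a gradedly almost hyperdefinable group $G$ over $M$, which has a generic element interbounded with $f_{01}$ over $M$.
\end{fact}

Let us spell out what we use of these notions, working over $M$. We have $G=X/R$, where $X$ is a type-definable set of tuples and $R$ is an invariant equivalence relation. Both $R$ and the preimage $P\subseteq X^3$ of the graph of multiplication are directed unions of type-definable relations $R_i$ and $P_i$, with $R_i$ reflexive and symmetric. Say that the formal equation $x=y$, or $xy=z$, has {\em level $i$} if $R_i(x,y)$, or $P_i(x,y,z)$, holds. An equation is a {\em consequence} of some others if it holds in the group which they present. The group axioms hold gradedly and $R$ is gradedly almost type-definable, which yields:
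\begin{itemize}
\item[(G1)] For all $i$ and $n$ there is $j$ such that any equation $x=y$ or $xy=z$ which is a consequence of $n$ equations of level $i$ has level $j$.
\item[(G2)] For some $i$, any two coordinates of a triple in $P_i$ can be prescribed arbitrarily in $X$, and each $R$-class is covered by boundedly many sets of the form $R_i(x,c)$.
\end{itemize}
Two classes are independent if they have independent representatives. If $g_R$ is generic and $h_R$ is independent from it, then $g_Rh_R^{-1}$ is independent from $h_R$. Finally, two objects are interbounded if each has boundedly many conjugates over the other.

We shall often take the {\em ultraproduct} of a family of configurations of tuples and models. This means that we enclose each configuration in a model, form the ultraproduct, and embed it in $\mathfrak M$, fixing any small set which is common to all the enclosing models.

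\begin{fact}\label{FactUltra}
Independence over models is preserved by ultraproducts: if $a_i\ind_{M_i}b_i$ for all $i$, and $(a,b,M)$ is an ultraproduct of the $(a_i,b_i,M_i)$, then $a\ind_M b$.
\end{fact}

Indeed, $b_i$ begins an $M_ia_i$-indiscernible sequence in which the type of each term over $M_i$ and the earlier terms is finitely satisfiable in $M_i$. These properties pass to the ultraproduct, where Kim's lemma applies.

\section{The local theory}

In this section we develop some stabilizer theory for definable sets carrying an approximate group law. Unidimensionality is not assumed. The variables may be infinite tuples, of which each formula mentions only a finite part.

\begin{defn}\label{DefRough}
A {\em rough group} consists of $\emptyset$-definable sets $Y_0\supseteq Y_1\supseteq\dots\supseteq Y_6$ and two $\emptyset$-definable relations on $Y_0$: a reflexive symmetric one written $x\doteq y$, and a ternary one written $xy\doteq z$. Their true instances are called {\em basic equations}. We require:
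\begin{itemize}
\item[(R1)] If $x,y\in Y_{n+1}$, then each of $xy\doteq z$, $xz\doteq y$ and $zx\doteq y$ has a solution $z\in Y_n$.
\item[(R2)] If $(x_j:j<\omega)$ is an indiscernible sequence in $Y_0$ and $x_0=x_1$ is a consequence of at most $1000$ basic equations, then $x_0\doteq x_1$.
\end{itemize}
\end{defn}

Fix a rough group. For group words $w,w'$ in at most ten elements of $Y_0$, write $w\approx w'$ if $w=w'$ is a consequence of at most $100$ basic equations. This is a definable condition. It need not be transitive, but we shall only ever combine a few short derivations, and the bound $100$ will not be reached. In particular our inductive constructions start afresh from basic equations at each step. We say that $x\in Y_0$ is {\em near} a model $N$ if $x\doteq c$ for some $c$ in $N$.

\begin{lem}\label{LemTrace}
For each $x\in Y_0$ there is a unique boundedly closed set $\tr x\subseteq\bdd(x)$, the {\em trace} of $x$, such that $x$ is near a model $N$ if and only if $\tr x\subseteq\dcl(N)$. Moreover:
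\begin{enumerate}
\item There is $c\doteq x$ with $c\ind_{\tr x}x$.
\item If $z\approx w(x_1,\dots,x_n)$, then $\tr z\subseteq\bdd(\tr{x_1},\dots,\tr{x_n})$.
\item If $C\supseteq\tr x$ is boundedly closed and $x'\equiv_Cx$, then $x=x'$ is a consequence of four basic equations. Hence if $\tr x\ind_MB$, there is $x'\equiv_Mx$ with $x'\approx x$ and $x'\ind_MB$.
\end{enumerate}
\end{lem}

\begin{proof}
We first observe:
\begin{itemize}
\item[$(*)$] if $x\ind_Nc$ and $x=c$ is a consequence of $500$ basic equations, then $x$ is near $N$.
\end{itemize}
For this, take a Morley sequence $(x_j)$ over $N$ of a coheir of $\tp(x/N)$, starting with $x$ and indiscernible over $Nc$. Then $x_0\doteq x_1$ by (R2), and we conclude by finite satisfiability.

Consider all pairs $(y,c)$ with $y\equiv x$ and $y\doteq c$. Each condition $D(\tp(y/c),\varphi,m)\geq n$ on the local ranks is type-definable in $(y,c)$. So, after well-ordering the pairs $(\varphi,m)$, compactness gives a pair whose sequence $D(y/c)$ of local ranks is lexicographically maximal. We may assume $y=x$. Put $\tr x=\bdd(\cb(x/c))$, so that (1) holds.

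Suppose that $x\doteq c'$ with $c'$ in $N$. Let $x'$ realize the Lascar strong type of $x$ over $c$, with $x'\ind_cN$. As $x'\doteq c\doteq x\doteq c'$, by $(*)$ we have $x'\doteq c''$ for some $c''$ in $N$. Coordinatewise,
$$
D(x'/c'')\geq D(x'/N)\geq D(x'/Nc)=D(x/c),
$$
and by maximality these are equalities. Thus $x'\ind_Nc$, whence $\tr x\subseteq\dcl(N)$. Applying this to all models containing $x$ gives $\tr x\subseteq\bdd(x)$. Conversely, suppose that $\tr x\subseteq\dcl(N)$. Moving $c$ over $\bdd(x)$ we may assume $c\ind_{\tr x}Nx$. Then $x\ind_Nc$, so $x$ is near $N$ by $(*)$. This equivalence clearly determines $\tr x$.

For (2), suppose that $x_i\doteq c_i$ with $c_i$ in $N$ for each $i$. Since $N$ is an elementary substructure, it contains a copy of the system of equations witnessing $z\approx w(x_1,\dots,x_n)$, in which the copy $x_i'$ of $x_i$ satisfies $x_i'\doteq c_i$. If $z'$ is the copy of $z$, then $z=z'$ is a consequence of $220$ basic equations. So $z$ is near $N$ by $(*)$.

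For (3), by (1) there is $c\doteq x$ with $c\ind_Cx$. If $x'\ind_Cx$, the independence theorem gives $c'$ with $x\doteq c'\doteq x'$. In general, pass through a third conjugate independent from both. For the last assertion take $C=\bdd(M\tr x)$ and $x'\ind_CB$.
\end{proof}

We write $\tr{xy}$ for the trace of any $z$ with $xy\doteq z$, and likewise for other short words. By (2) the choice of $z$ does not matter. By (3), independence of traces over a model can always be witnessed by independence of $\approx$-close conjugates. Hence it is preserved by ultraproducts, as are being near a model and its negation. Also by (3), we may apply the independence theorem to traces, at the cost of replacing elements by $\approx$-close conjugates.

The next notion is a variant of the fundamental order of Lascar and Poizat \cite{LP}, in which types are compared up to right translation.

\begin{defn}
Let $M$ be a model and $x\in Y_2$. The {\em law} $[x/M]$ is the complete theory of $M$ expanded by predicates for the sets $\{b\in M:\ \models\varphi(x,b)\}$, for all formulas $\varphi$. For laws $\mu,\mu'$ we write $\mu\leq\mu'$ if there are pairs with $[x/M]=\mu$ and $[x'/M']=\mu'$, and a model $N\supseteq M\cup M'$, such that $x\ind_MN$ and $x^{-1}x'$ is near $N$. We write $\mu\sim\mu'$ if $\mu\leq\mu'\leq\mu$.
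\end{defn}

The law of an ultraproduct is the limit of the laws of the factors, so the laws form a compact Hausdorff space $\mathcal L$. By the Keisler--Shelah theorem, two pairs with the same law have conjugate ultrapowers. Consequently, if $\mu\leq\mu'$ and we are given configurations containing pairs with these laws, then after taking ultrapowers and moving the first configuration by an automorphism, we may assume that the given pairs witness $\mu\leq\mu'$.

\begin{lem}\label{LemOrder}
The relation $\leq$ is a closed preorder on $\mathcal L$. Moreover, for $x,z\in Y_2$:
\begin{enumerate}
\item If $x^{-1}z$ is near $M$, then $[x/M]\sim[z/M]$.
\item If $M\subseteq N$, then $[x/N]\leq[x/M]$, and $[x/N]\sim[x/M]$ if and only if $\tr x\ind_MN$.
\item If $z\approx xy$ and $\tr x\ind_M\tr y$, then $[x/M]\leq[z/M]$. If in addition $[z/M]\leq[x/M]$, then $\tr z\ind_M\tr y$.
\end{enumerate}
\end{lem}

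\begin{proof}
Closedness follows from Fact \ref{FactUltra}. For transitivity we may assume that the two witnessing configurations are $(M,x,M',x',N)$ and $(M',x',M'',x'',N')$, with $N'\ind_{M'x'}Nx$. Then $N'\ind_{M'}Nx$, so $x\ind_MNN'$. Any model containing $NN'$ and independent from $x$ over $M$ is a witness, by Lemma \ref{LemTrace}(2).

Part (1) and the inequality in (2) are immediate. If $\tr x\ind_MN$, then $[x/M]\leq[x/N]$ by Lemma \ref{LemTrace}(3). Conversely, suppose that $\mu=[x/M]\leq[x/N]$, but $\tr x$ forks with $N$ over $M$. The partial type over $N$ saying that $z\approx x'$ for some $x'\equiv_Nx$ has only forking completions. So there are $m$ and a formula $\varphi(z,b)$ over $N$ which $m$-divides over $M$ and holds of every $z\approx x$.

We claim that for each $l$ there are $x^*\in Y_2$, models $M_1\subseteq N_1\subseteq\dots\subseteq M_l\subseteq N_l$, elements $x_i\in Y_2$ and tuples $b_i$ in $N_i$, such that $\mu\leq[x^*/N_l]$ and for each $i$:
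\begin{itemize}
\item $x_i^{-1}x^*$ is near $M_i$;
\item $\varphi(z,b_i)$ $m$-divides over $M_i$, and holds of every $z\approx x_i$.
\end{itemize}
The case $l=1$ is given. These conditions are preserved by ultrapowers. So for the inductive step we may assume that $\mu\leq[x^*/N_l]$ is witnessed by $(M,x)$, $(N_l,x^*)$ and some model $M_{l+1}$. Move $N,b$ over $Mx$ so that $N\ind_{Mx}M_{l+1}$. Then $Nx\ind_MM_{l+1}$, and therefore $\varphi(z,b)$ $m$-divides over $M_{l+1}$. Put $x_{l+1}=x$ and $b_{l+1}=b$, and choose a model $N_{l+1}\supseteq NM_{l+1}$ with $x\ind_NN_{l+1}$. Then $\mu\leq[x/N]\leq[x^*/N_{l+1}]$, which proves the claim.

Let $\Phi(y;v,b)$ say that there are $z,w$ with $zw\doteq y$ and $w\doteq v$, and that every such $z$ satisfies $\varphi(z,b)$. For suitable $v_i$ in $M_i$, the formula $\Phi(y;v_i,b_i)$ holds of $x^*$, and it $m$-divides over $M_i$. So $\Phi$ has arbitrarily long $m$-dividing chains, contradicting simplicity.

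For (3), choose a model $N\supseteq M$ such that $y$ is near $N$ and $\tr x\ind_MN$. Then $[x/M]\sim[x/N]\sim[z/N]\leq[z/M]$, and (2) applies.
\end{proof}

For $x,y\in Y_1$, we say that $x$ {\em absorbs} $y$ over $M$ if both $\tr x$ and $\tr{xy}$ are independent from $\tr y$ over $M$.

\begin{remark}\label{RemDouble}
If $x\in Y_2$ absorbs $y$ over $M$, then there is $x'y'\equiv_Mxy$ such that $x^{-1}x'\approx yy'^{-1}$, $\tr y\ind_M\tr{y'}$, and each of $\tr x$, $\tr{x'}$ is independent from $\tr y\tr{y'}$ over $M$.
\end{remark}

\begin{proof}
Let $xy\doteq z$, and let $x'y'z'$ be an independent conjugate of $xyz$ over $\bdd(M\tr z)$. Then $z'\approx z$, and $\tr y,\tr{y'},\tr z$ are independent over $M$. As $\tr x\subseteq\bdd(\tr z\tr y)$ and $\tr x\ind_M\tr y$, we get $\tr x\ind_M\tr y\tr{y'}$. The same holds for $x'$.
\end{proof}

For a type $p\in S(M)$ containing $Y_5$, let $\St(p)$ be the set of $h\in Y_4$ such that $xh\doteq x'$ for some realizations $x,x'$ of $p$ with $\tr x\ind_M\tr h$ and $\tr{x'}\ind_M\tr h$. By Lemma \ref{LemTrace}(3) this set is type-definable over $M$. The usual properties of stabilizers \cite{Pi98,Wa} take the following form.

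\begin{lem}\label{LemStab}
Let $p\in S(M)$ contain $Y_5$.
\begin{enumerate}
\item If $g,h\in\St(p)$ have independent traces over $M$, then each of $g^{-1}$ and $gh$ is $\approx$ an element of $\St(p)$.
\item There is $\sigma\in S(M)$ extending $\St(p)$ such that, whenever $k\models\sigma$, $g\in\St(p)$ and $\tr k\ind_M\tr g$, both $\tr{kg}$ and $\tr{gk}$ are independent from $\tr g$ over $M$.
\item If $x\models p$, $g\in\St(p)$, $\tr x\ind_M\tr g$ and $y\in Y_2$ satisfies $y\approx xg$, then $[y/M]\leq[x/M]$.
\end{enumerate}
\end{lem}

\begin{proof}
All independence is over $M$.

(1) For inverses, exchange $x$ and $x'$ in the definition. For products, the independence theorem gives realizations $x',x,x''$ of $p$ with $x'g\approx x$ and $xh\approx x''$, such that $\tr x\ind\tr g\tr h$, $\tr{x'}\ind\tr g$ and $\tr{x''}\ind\tr h$. Then each of $\tr{x'}$, $\tr{x''}$ is independent from $\tr g\tr h$. So any $k\in Y_4$ with $x'k\doteq x''$ will do.

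(2) Every chain in $\{[h/M]:h\in\St(p)\}$ has an upper bound in this set. Indeed, take an ultraproduct $(M^*,h)$ along an ultrafilter containing the final segments of the chain. Then $h\in\St(p)$, the law $[h/M^*]$ is an upper bound as $\leq$ is closed, and $[h/M^*]\leq[h/M]$. So some $h\in\St(p)$ has maximal law. By (1) and Lemma \ref{LemOrder}(3), an element of maximal law absorbs each $g\in\St(p)$ whose trace is independent from its own, and the product again has maximal law. Let $h'$ be an independent conjugate of $h$ over $M$, and take $k\in\St(p)$ with $k\approx hh'^{-1}$. Both $k$ and its inverse $h'h^{-1}$ have maximal law. Since $\tr{gk}=\tr{k^{-1}g^{-1}}$, the type $\sigma=\tp(k/M)$ is as required.

(3) Take $k\models\sigma$ independent from $g$, and $k'\in\St(p)$ with $k'\approx gk$. Then $\tr{k'}\ind\tr g$. By the independence theorem we may assume also that $\tr{k'}\ind\tr x\tr g$ and that $xk'\approx x'$ for some $x'\models p$. Now $\tr k\ind\tr x\tr g$ and $x'\approx yk$, so $[y/M]\leq[x'/M]=[x/M]$.
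\end{proof}

The following property is all that this section needs from unidimensionality.

\begin{defn}\label{DefDiscrete}
$T$ has {\em discrete quotients} if, whenever $M\subseteq M^*$ are models and $h\in\dcl(M^*)\setminus\dcl(M)$, there are $e\in\bdd(Mh)\setminus\dcl(M)$ and a formula $\psi$ over $M^*$ such that, for every model $N\supseteq M$, we have $e\in\dcl(N)$ if and only if $\psi$ has a solution in $N$.
\end{defn}

We come to the main result of the section. It says that some type behaves like the generic type of a group, with respect to {\em all} the elements of a definable set containing it.

\begin{thm}\label{ThmLocal}
Suppose that $T$ has discrete quotients, and that a model $M_0$ is named by constants. Suppose that $\gamma\in S(M_0)$ contains $Y_6$, that its realizations are not near $M_0$, and that $\tr{aa'^{-1}}\ind\tr{a'}$ for all independent $a,a'\models\gamma$.

Then there are a model $M$, a type $\sigma\in S(M)$ whose realizations are not near $M$, and an $M$-definable set $Z\subseteq Y_4$ belonging to $\sigma$, such that for all $s\in Z$ and $k\models\sigma$ with $k\ind_Ms$:
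\begin{enumerate}
\item $\tr{ks}\ind_M\tr s$;
\item if $s\models\sigma$, then also $\tr{ks}\ind_M\tr k$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $K$ be the set of laws of pairs $(M,x)$ such that $x$ absorbs over $M$ some element which is not near $M$. Taking ultraproducts shows that $K$ is closed. It contains $\mu_0=[a/M_0]$, where $a\models\gamma$.

Let $E=\{(\mu,\mu'):\mu'\leq\mu\}$, and let $\tau$ be an open neighbourhood of $E$ in $\mathcal L^2$. Call $\nu$ {\em $\tau$-reachable} if there is a finite sequence $\mu_0\leq\mu_1\leq\dots\leq\mu_l=\nu$ in $K$, with $l\geq1$ and $(\mu_i,\mu_{i+1})\in\tau$ for all $i<l$. Given a chain of $\tau$-reachable laws, let $\nu\in K$ be a cluster point of the corresponding net. Then $\nu$ is an upper bound. As $(\nu,\nu)\in\tau$, we have $(\mu,\nu)\in\tau$ for some $\mu$ in the chain, so $\nu$ is $\tau$-reachable. Hence there is a maximal $\tau$-reachable law $\nu_\tau$.

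Call $[x/M]$ {\em narrow} if $x_0^{-1}x$ is near $M$ for some $x_0\in Y_5$. This is expressed by a single sentence of the law.

\medskip\noindent
{\em Claim. For some $\tau$, the law $\nu_\tau$ is narrow.}

\smallskip
Suppose not. For each $\tau$ take a sequence $\mu_0\leq\dots\leq\mu_l=\nu_\tau$ as above. Realizing the inequalities one at a time from the top, we find $x$ and models
$$
M=N_l\subseteq N_{l-1}\subseteq\dots\subseteq N_0
$$
with $[x/M]=\nu_\tau$ and $[x/N_i]\sim\mu_i$. Any type with law $\mu_0$ is an heir of $\gamma$, since $M_0$ is named. So the last step also provides $a\models\gamma$ and $v$ in $N_0$ with $a\ind N_0$ and $x\approx av$. Take the ultraproduct of these configurations, along an ultrafilter containing $\{\tau:\tau\subseteq\tau_0\}$ for each $\tau_0$. Keep the letters $x,a,v,M,N_0$ for the result, and let $M^*$ be the ultraproduct of the enclosing models. Then $[x/M]$ is not narrow, and still $a\models\gamma$, $a\ind N_0$ and $x\approx av$. Put $h=\cb(\tr x/N_0)$.

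We check that $h\in\tr x$. Let $a'x'$ be an independent conjugate of $ax$ over $N_0$, and let $ba'\doteq a$. Then $\tr b\ind\tr{a'}N_0$, $\tr{x'}\subseteq\bdd(\tr{a'}N_0)$ and $x\approx bx'$. Hence $\tr x\ind_{\tr{x'}}N_0$. Since also $\tr x\ind_{N_0}\tr{x'}$, we get $h\in\tr{x'}$, and so $h\in\tr x$ by conjugation over $N_0$.

Next we check that $h\notin\dcl(M)$. Otherwise $\tr x\ind_MN_0$, so there is $x_1\equiv_Mx$ with $x_1\ind_Mv$ and $x_1\approx av$. Take $x_2\equiv_Mx_1$ with $\tp(x_2/Mx_1)$ finitely satisfiable in $M$. By the independence theorem there are $v'$ and $a_1,a_2\in Y_6$ with $x_1\approx a_1v'$ and $x_2\approx a_2v'$. So $x_1\approx bx_2$ for some $b\in Y_5$. By finite satisfiability, $x_1\approx b'c$ for some $b'\in Y_5$ and $c$ in $M$. This makes $[x/M]$ narrow, a contradiction.

Now take $e$ and $\psi$ as in Definition \ref{DefDiscrete}. The formula $\psi$ has a solution in $N_0$ and none in $M$. Choose representatives for its parameters, giving formulas $\psi_\tau$. For almost all $\tau$, there is an index $i$ such that $\psi_\tau$ has a solution in the model $N_i$ of the $\tau$-th configuration, but none in $N_{i+1}$. Let $N^+$ and $N^-$ be the ultraproducts of these $N_i$ and $N_{i+1}$ respectively. Then $M\subseteq N^-\subseteq N^+$ and
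$$
e\in\dcl(N^+)\setminus\dcl(N^-).
$$
On the other hand, the limit of the corresponding pairs $(\mu_i,\mu_{i+1})$ lies in the closure of every neighbourhood of the closed set $E$, and hence in $E$. As $\leq$ is closed, it follows that $[x/N^-]\leq[x/N^+]$. By Lemma \ref{LemOrder}(2), $\tr x\ind_{N^-}N^+$. This is impossible, since $e\in\bdd(M\tr x)$. The Claim is proved.

\medskip
Fix such a $\tau$ and write $\nu=\nu_\tau$. Choose a pair $(M,x)$ witnessing $\nu\in K$, and $x_0\in Y_5$ with $x_0^{-1}x$ near $M$. Put $p=\tp(x_0/M)$, so that $[x_0/M]\sim\nu$. Let $x$ absorb $y$, with $y$ not near $M$. Take $x'y'$ as in Remark \ref{RemDouble}, and $x_0'$ with $x_0'x'\equiv_Mx_0x$. If $g\in Y_4$ and $x_0g\doteq x_0'$, then $\tr g$ is interbounded with $\tr{yy'^{-1}}$ over $M$. So $g\in\St(p)$, and $g$ is not near $M$ because $\tr y\ind_M\tr{y'}$. Let $\sigma$ be given by Lemma \ref{LemStab}(2). Its realizations are not near $M$, as those independent from $g$ absorb $g$. Also (2) holds.

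Consider now tuples $(x,s,k,t,y)$ such that
$$
x\models p,\quad s\in Y_4,\quad k\models\sigma,\quad sk\doteq t\in Y_3,\quad xt\doteq y\in Y_2,
$$
and $x,s,k$ are independent over $M$. For such a tuple, $\nu\leq[y/M]$ by Lemma \ref{LemOrder}(3). Moreover $[y/M]\in K$. Indeed, if $g\models\sigma$ is independent from the tuple over $M$, then $\tr x\tr s\tr{kg}\ind_M\tr g$, so $y$ absorbs $g$.

There is $Z\subseteq Y_4$ in $\sigma$ such that $(\nu,[y/M])\in\tau$ whenever $s\in Z$. For otherwise an ultraproduct of counterexamples gives an ultrapower $M'$ of $M$ and a tuple as above, with $s\models\sigma$ and $(\nu,[y/M'])\notin\tau$. (Independence over $M$ is preserved because the types of $x$ and $k$ are fixed.) But then Lemma \ref{LemStab}(1) and (3) give $[y/M']\leq[y/M]\leq\nu$, so the pair lies in $E\subseteq\tau$.

Let $s\in Z$, and complete it to a tuple as above. Then $[y/M]$ is $\tau$-reachable, so $[y/M]\leq\nu$ by maximality. Thus $[xs/M]\leq[y/M]\leq[x/M]$, and $x$ absorbs $s$ by Lemma \ref{LemOrder}(3). By Remark \ref{RemDouble} there are $s'$ with $\tr{s'}\ind_M\tr s$, and $g\in\St(p)$ with $g\approx ss'^{-1}$. Given any $k\models\sigma$ with $k\ind_Ms$, we may choose these so that $k\ind_Mss'g$. As $k$ absorbs $g$, we get $\tr{kg}\ind_M\tr s\tr{s'}$, and hence $\tr{kg}\tr{s'}\ind_M\tr s$. Since $ks\approx kgs'$, this proves (1).
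\end{proof}

\section{Unidimensionality and the global theory}

We now apply the previous section to a Galois group.

\subsection*{Assumption} $T$ is a complete simple unidimensional theory.

\medskip
A union of a chain of nonalgebraic $1$-types is nonalgebraic, so by local character there is a $1$-type of $\SU$-rank $1$. We name its parameters and let $\Q$ be its set of realizations. We say that $\tp(e/A)$ is {\em almost internal} if $e\in\bdd(B,\Q)$ for some $B\supseteq A$ with $e\ind_AB$. If $b\ind_Ah$ and $d$ is a tuple from $\Q$, then $\cb(bd/Ah)$ is almost internal over $A$. This is because it is bounded over a Morley sequence $(b_jd_j:j<\omega)$, and $(b_j:j<\omega)$ is independent from $h$ over $A$.

\begin{lem}\label{LemDiscrete}
Let $A$ and $h\notin\bdd(A)$ be hyperimaginaries, both in $\dcl(M^*)$ for a model $M^*$.
\begin{enumerate}
\item There are a real set $B$ with $A\in\dcl(B)$ and $h\ind_AB$, and $d\in\Q$ with $d\in\bdd(Bh)\setminus\acl(B)$.
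\item There are $e\in\bdd(Ah)\setminus\bdd(A)$ and a formula $\psi$ over $M^*$, such that for every model $N$ with $A\in\dcl(N)$, we have $e\in\dcl(N)$ if and only if $\psi$ has a solution in $N$. Moreover $\tp(e/A)$ is almost internal and of finite $\SU$-rank.
\end{enumerate}
In particular $T$ has discrete quotients.
\end{lem}

\begin{proof}
(1) Let $a$ be a real tuple with $h\in\dcl(a)$. Start with any real $B$ such that $A\in\dcl(B)$ and $h\ind_AB$. Then $a\not\subseteq\acl(B)$. By unidimensionality there are $B'\supseteq B$ with $a\ind_BB'$, and $d\in\Q\cap\acl(B'a)$ outside $\acl(B')$. If $d\in\bdd(B'h)$ we are done. If not, then $h\ind_AB'd$, while $a$ forks with $B'd$ over $B$. In that case repeat with $B'd$ in place of $B$, taking unions at limit stages. By local character the process stops.

(2) Take $B,d$ as in (1) with $Bd\ind_{Ah}M^*$, and put $e=\cb(Bd/Ah)=\cb(Bd/M^*)$. Then $d\in\bdd(Be)$, so $e\notin\bdd(A)$, and $\tp(e/A)$ is almost internal. Let $w$ enumerate $M^*$, and regard $\pi=\tp(w/e)$ as a partial type over $M^*$. Every realization $w'$ of $\pi$ has $e\in\dcl(w')$, and hence $d\in\acl(Bw')$. By compactness there is $\psi\in\pi$ such that $d\in\acl(Bw')$ for every solution $w'$ of $\psi$.

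If $e\in\dcl(N)$, then $\pi$ is equivalent to a partial type over $N$. So $\psi$ is implied by a consistent formula over $N$, and has a solution in $N$. Conversely, suppose that $\psi$ has a solution in $N$. Move $Bd$ over $M^*$ so that $Bd\ind_{M^*}N$. Then $B\ind_AM^*N$ and $d\in\acl(BN)$, so $Bd\ind_NM^*$. Hence $e\in\dcl(N)$.

Finally, write $e\in\bdd(C,d_0,d_1,\dots)$ with $C$ real, $A\in\dcl(C)$, $e\ind_AC$ and $d_j\in\Q$. If no finite set of the $d_j$ sufficed, then for each $n$ some model containing $C,d_0,\dots,d_n$ would contain no solution of $\psi$. An ultraproduct of these models would contain $C$ and all the $d_j$, but no solution of $\psi$, which is absurd. So $\SU(e/A)$ is finite.
\end{proof}

The next lemma provides a fundamental system of solutions. It is in essence contained in \cite{SW,BW}, and we give the short proof.

\begin{lem}\label{LemFund}
Let $A$ be boundedly closed, and let $r=\tp(e/A)$ be almost internal and of finite $\SU$-rank. There is a finite tuple $u$ of realizations of $r$ such that every realization of $r$ lies in $\bdd(A,u,\Q)$.
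\end{lem}

\begin{proof}
Let $e\in\bdd(Bd)$, with $e\ind_AB$ and $d$ a tuple from $\Q$. The canonical base $\cb(ed/B)$ is bounded over a Morley sequence, which we take independent from $ed$ over $B$. As the rank is finite, it follows that $e\in\bdd(A,b,\Q)$ for a finite tuple $b$ of realizations of $r$ with $b\ind_Ae$. In the same way $b\in\bdd(A,c,\Q)$ for a finite tuple $c$ of realizations of $r$ with $c\ind_Ab$. Let $u$ consist of $\SU(r)+1$ independent $A$-conjugates of $c$. Any $e'\models r$ is independent over $A$ from one of them, say $c'$. The independence theorem gives $b'$ with $b'e'\equiv_Abe$ and $b'c'\equiv_Abc$. So $e'\in\bdd(A,c',\Q)$.
\end{proof}

We next reduce the problem to finding one definable set of finite rank. To avoid eliminating hyperimaginaries we use a form of co-analysability \cite{HHM}.

\begin{lem}\label{LemReduce}
Suppose that $D$ is an infinite set definable over a model $N$, and that $\SU(d/N)<\omega$ for all $d\in D$. Then every finite tuple has finite $\SU$-rank.
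\end{lem}

\begin{proof}
The two previous lemmas hold for any type of rank $1$. So, enlarging $N$, we may assume in this proof that $\Q\subseteq D$. Fix a finite tuple of variables $x$. Let the {\em thin} formulas $\varphi(x,y)$ form the least class of formulas over $N$ which contains those with uniformly finite instances and is closed under the following operations:
\begin{itemize}
\item disjunction;
\item passing from $\varphi(x,yt)$ to $\exists t\in D\,\varphi(x,yt)$;
\item passing from $\varphi$ to any formula each of whose instances implies an instance of $\varphi$.
\end{itemize}
By induction and the Lascar inequalities, if $\varphi$ is thin and $\varphi(a,b)$ holds, then $\SU(a/Nb)<\omega$. (For the last operation, choose the parameters of the larger instance independent from $a$ over $Nb$.) So it suffices to show that $x=x$ is thin.

Suppose not, and call a complete type over a set containing $N$ {\em thick} if it contains no instance of a thin formula. The instances of thin formulas generate a proper ideal, so thick types exist. By the third operation, a formula in this ideal is equivalent to an instance of a thin formula with the same parameters. Hence a thick type has a thick extension to any larger set. Thick types are nonalgebraic, and are closed under unions of chains. By the second operation, if $\tp(a/C)$ is thick then so is $\tp(a/Cd)$ for every tuple $d$ from $D$.

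Let $\tp(a/C)$ be thick, with $C$ a model. Take $e\in\bdd(Ca)\setminus\bdd(C)$ from Lemma \ref{LemDiscrete}, $u$ from Lemma \ref{LemFund}, and a model $C'\supseteq C$ with $u\in\dcl(C')$. Moving $ae$ over $C$, we may assume that $\tp(a/C')$ is thick. Now $e\in\bdd(C'd)$ for some tuple $d$ from $\Q$. So $\tp(a/C'd)$ is a thick forking extension of $\tp(a/C)$. Iterating this contradicts local character.
\end{proof}

\begin{lem}\label{LemGalois}
Suppose that some element is not algebraic over $\Q$. Then, after naming a model $M_0$, there are a rough group and a type $\gamma$ as in Theorem \ref{ThmLocal}.
\end{lem}

\begin{proof}
We first construct the Galois group, along the lines of \cite{BW}. For a hyperimaginary $v$, let $v^\Q$ be the bounded closure of its canonical base over any sufficiently large small subset of $\Q$. This is the least boundedly closed subset of $\bdd(\Q)$ over which $v$ is independent from $\Q$. Being small and invariant over $v$, it is contained in $\bdd(v)$.

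Let $a\notin\acl(\Q)$ and $A_0=a^\Q$. Take $e\in\bdd(A_0a)\setminus A_0$ from Lemma \ref{LemDiscrete}, and $u$ from Lemma \ref{LemFund}. Since $e\ind_{A_0}\Q$, neither $e$ nor $u$ lies in $\bdd(\Q)$. Put $A=(A_0u)^\Q$, let $u_0,u_1,u_2$ be independent realizations of $\tp(u/A)$, and put $f_{ij}=(Au_iu_j)^\Q$. Each $u_i$ is independent from $\Q$ over $A$, and any two are interbounded over $\Q$. Hence the $(u_i,u_j,f_{ij})$ are triangles over $A$. The $f_{ij}$ are pairwise independent, as for instance $f_{01}\ind_Au_1u_2$. Also $f_{02}\subseteq\bdd(u_0f_{01}f_{12})$ and $u_0\ind_A\Q$, so $f_{02}\subseteq\bdd(f_{01}f_{12})$, and symmetrically. We thus have a tetrahedron.

The rank of $f_{01}$ over $A$ is finite and nonzero. So $f_{01}\subseteq\bdd(Ac)$ for a finite tuple $c$ from $\Q$, which we take independent from the tetrahedron over $f_{01}$. Adjoin to $A$ a basis of $c$ over $f_{01}$. This basis is independent from the tetrahedron, and over the new $A$ the tuple $c$ is interbounded with $f_{01}$. Apply Fact \ref{FactGroup}, and name the resulting model $M_0$. We obtain $G=X/R$ and $g\in X$ whose class is generic and interbounded with the nonalgebraic finite real tuple $c$. Put $\gamma=\tp(g)$, and fix $i$ as in (G2).

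We note two consequences of the covering property in (G2).
\begin{itemize}
\item[(a)] If $x_R$ and $y_R$ are independent, there are independent $x',y'$ with $R_i(x,x')$ and $R_i(y,y')$. For, given independent representatives $x_1,y_1$, we can choose the centres of a covering of $x_R$ independent from $y_1$ over $x_1$, and take $x'$ among them. Then do the same for $y$.
\item[(b)] There is $j\geq i$ such that $R_j(g_0,g_1)$ holds for every indiscernible sequence $(g_n)$ lying in one class. For, once the sequence is stretched, two of its terms lie in the same member of a covering.
\end{itemize}

Let $J$ be the set of indiscernible sequences $(g_n:n<\omega)$ in $X$ whose terms lie in distinct classes. We claim that $J$ is type-definable. Let $(g_n)$ be any indiscernible sequence in $X$. Take $x_0c_0\equiv gc$ independent from $g_0$, and $b_0$ with $P_i(b_0,g_0,x_0)$. By genericity and (a) there are independent $b,g_0'$ which are $R_i$-related to $b_0,g_0$ respectively. Extend $g_0g_0'$ to an indiscernible sequence $(g_ng_n')$. As $b\ind g_0'$, there is $b'$ with $b'g_n'\equiv bg_0'$ for all $n$. Using (G1), and extracting an indiscernible sequence, we conclude that for some $i'$ depending only on $i$:
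\begin{itemize}
\item[$(\dagger)$] there are $b'\in X$ and an indiscernible sequence $(x_nc_n)$ of realizations of $\tp(gc)$, with $P_{i'}(b',g_n,x_n)$ for all $n$.
\end{itemize}
For any witnesses of $(\dagger)$, we have $R(g_0,g_1)$ if and only if $R(x_0,x_1)$. By interboundedness, this holds if and only if $c_0=c_1$. So $J$ is defined by the existence of witnesses with $c_0\neq c_1$, proving the claim.

Let $j'$ be given by (G1) for $j$ and $n=1000$. By the claim and compactness, $R_{j'}$ implies a formula $\delta$ which fails of the first two terms of every sequence in $J$. By (b), an indiscernible sequence in $X$ with $\delta(g_0,g_1)$ satisfies $R_j(g_0,g_1)$. We now use compactness three more times. First choose a definable $Y\supseteq X$, a reflexive symmetric definable relation $x\doteq y$ containing $R_j$, and a definable relation $xy\doteq z$ containing $P_j$, such that $\delta(x,y)$ holds whenever $x=y$ is a consequence of $1000$ basic equations among elements of $Y$. This is possible as there are only finitely many patterns of such equations. Next choose a definable $Y_0$ with $X\subseteq Y_0\subseteq Y$, such that every indiscernible sequence in $Y_0$ with $\delta(g_0,g_1)$ satisfies $g_0\doteq g_1$. This gives (R2). Finally, using (G2), choose $Y_1,\dots,Y_6\supseteq X$ in turn so that (R1) holds.

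If $g$ were near $M_0$, a Morley sequence in $\gamma$ would satisfy $\delta(g_0,g_1)$, whereas it belongs to $J$. If $a,a'\models\gamma$ are independent and $P_i(b,a',a)$, then $b_R$ and $a'_R$ are independent, so $\tr b\ind\tr{a'}$ by (a).
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{ThmMain}
Every unidimensional simple theory is supersimple. Moreover, every type of a finite tuple has finite $\SU$-rank.
\end{thm}

\begin{proof}
If every element is algebraic over $\Q$, this is clear. Otherwise Lemmas \ref{LemDiscrete} and \ref{LemGalois} allow us to apply Theorem \ref{ThmLocal}, and we obtain $M$, $\sigma$ and $Z$. We shall find a set $D$ as in Lemma \ref{LemReduce}.

By Lemmas \ref{LemDiscrete}(1) and \ref{LemTrace}(3), there are a model $N\supseteq M$, a realization $s_0$ of $\sigma$ with $s_0\ind_MN$, and $d_0\in\Q\cap\bdd(N\tr{s_0})$ outside $N$. Let $\ell$ enumerate the elements of $\bdd(N\tr{s_0})$ which are almost internal over $N$. Then $\tp(\ell/N)$ is itself almost internal. Let $r$ be the type over $N$ of an enumeration of a model containing $Ns_0$. Each $t\models r$ determines a conjugate $(k_t,\ell_t)$ of $(s_0,\ell)$. Consider the following type-definable condition $\Sigma$ on $(s,d,t,t',z,z')$:
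$$
t,t'\models r,\qquad \ell_t=\ell_{t'},\qquad t\ind_Nsd,\qquad k_ts\doteq z,\qquad z\doteq z'.
$$

Suppose that $\Sigma$ holds and $sd\equiv_Ns_0d_0$. Then $k_t,s,N$ are independent over $M$, so $\tr z\ind_N\tr{k_t}$ by Theorem \ref{ThmLocal}(2). Hence $\cb(\tr zd/N\tr{k_t})$ is almost internal over $N$, and so is bounded over $\ell_t$. As $d\in\bdd(N\tr s)\subseteq\bdd(N\tr z\tr{k_t})$, it follows that $d\in\bdd(N\tr z\ell_t)$. In particular $d\in\acl(t'z')$. By compactness there is a formula $\theta(s,d)$ in $\tp(s_0d_0/N)$, implying $s\in Z$, such that $\theta$ and $\Sigma$ together already imply $d\in\acl(t'z')$.

Let $D$ be defined by $\exists s\,\theta(s,d)$. It is infinite, since it contains $d_0$. Take any $(s,d)$ satisfying $\theta$. Choose $t\models r$ with $t\ind_Nsd$, and $z$ with $k_ts\doteq z$. By Lemma \ref{LemTrace}(1) and extension, we can complete these to a realization of $\Sigma$ in which $t'z'$ is independent from $d$ over $N\tr z\ell_t$. Therefore
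$$
d\in\bdd(N\tr z\ell_t).
$$
Now $k_t\ind_MNsd$, and $\tr z\ind_M\tr s$ by Theorem \ref{ThmLocal}(1). So $\tr z\ind_MNsd$, and in particular $d\ind_N\tr z$. As $\tp(\ell_t/N)$ is almost internal, so is $\tp(d/N)$. Being a real element, $d$ is then algebraic over independent parameters and finitely many elements of $\Q$. Thus $\SU(d/N)<\omega$, and Lemma \ref{LemReduce} finishes the proof.
\end{proof}

\begin{remark}
Supersimple theories eliminate hyperimaginaries \cite{BPW}. So every unidimensional simple theory does, and this hypothesis in \cite{Pi03,Sh11,Sh14} holds automatically for unidimensional theories.
\end{remark}

\begin{expl}
As is well known, one cannot allow two dimensions, even for countable stable theories. Let $G$ be a saturated model of the theory of the abelian group $\mathbb Z_{(p)}^{(\omega)}$. Every nonalgebraic type is nonorthogonal to the generic type of $G/pG$ or to that of $\bigcap_np^nG$, and both have rank $1$. But the chain of subgroups $p^nG$ shows that the theory is not superstable.
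\end{expl}

We end with two questions. In Theorem \ref{ThmLocal}, discreteness of quotients is used only in the Claim, and it would be interesting to know which other simple theories have this property. Also, Theorem \ref{ThmMain} places every unidimensional simple theory in the simple analogue of the finite rank setting of \cite{PP}. One may therefore ask whether, in such a theory, the strong canonical base property is equivalent to rigidity, up to commensurability, of its almost hyperdefinable Galois groups.

\end{document}
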